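\documentclass[reqno,11pt]{amsart}
\usepackage{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ii}{{\mathrm i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Point spectrum and the IDS]{Point spectrum implies absolute continuity of the integrated density of states}
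\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the point spectrum of a quasi-periodic Schr\"odinger operator on $\ell^2(\Z^d)$, with an analytic potential of one variable, always contributes an absolutely continuous measure to the density of states. In particular, the integrated density of states (IDS) is absolutely continuous wherever the spectrum is pure point for almost every phase. No condition is imposed on the dimension, the frequency, the coupling or the decay of the eigenfunctions. We deduce that the Aubry dual of point spectrum is absolutely continuous spectrum, which extends the theorem of Gordon, Jitomirskaya, Last and Simon from the cosine to all analytic potentials. The method also applies to long-range, matrix-valued and magnetic operators. It rests on a trace norm bound for Hankel operators of resolvents that is uniform up to the spectrum.
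\end{abstract}

\maketitle

\section{Introduction}

\subsection{Quasi-periodic Schr\"odinger operators on $\ell^2(\Z^d)$}
Let $\T=\R/\Z$. We study the operator
\begin{equation}\label{op-H}
(H_xu)_n=\sum_{|j|_1=1}u_{n+j}+V(x+\la n,\alpha\ra)u_n,\qquad n\in\Z^d,
\end{equation}
with phase $x\in\T$, frequency $\alpha\in\R^d$ and potential $V\in C^\omega(\T,\R)$. The coupling constant is absorbed in $V$. For $d=1$ and $V$ a multiple of $\cos 2\pi x$, this is the almost Mathieu operator (AMO).

Let $\mu_x$ be the spectral measure of $H_x$ and $\delta_0$, and let $\mu_x^{pp}$ be its pure point part. Put
\begin{equation}\label{def-nu}
\nu=\int_\T\mu_x\,dx,\qquad \nu^{p}=\int_\T\mu_x^{pp}\,dx .
\end{equation}
Then $\mathcal N(E)=\nu((-\infty,E])$ is the integrated density of states (IDS), and $\nu^p$ is the part of the density of states produced by eigenvalues.

If the measures $\mu_x$ are absolutely continuous, so is their average. In the localized regime they are atomic, and $\nu$ can be absolutely continuous only if the eigenvalues move enough with the phase. Eliasson \cite{Eli97} proved almost sure pure point spectrum for $d=1$, large $V$ and Diophantine $\alpha$. He then asked whether $\mathcal N$ is absolutely continuous or singular continuous \cite[Problem 4.2.1]{MY}. Absolute continuity has since been established in several regimes, each time by a quantitative analysis adapted to the regime. Behind these results lies a more basic question.

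\begin{problem}\label{prob}
Is the absolute continuity of the IDS a consequence of localization itself?
\end{problem}

We show that it is, even for the weakest notion of localization.

\begin{Theorem}\label{main}
Let $d\ge1$, $\alpha\in\R^d$ and $V\in C^\omega(\T,\R)$ be arbitrary. Then $\nu^p$ is absolutely continuous. Equivalently, if $S\subset\R$ has Lebesgue measure zero, then for almost every $x$ the operator $H_x$ has no eigenvalue in $S$.

In particular, if $\Omega$ is a Borel set and $H_x$ has no singular continuous spectrum in $\Omega$ for almost every $x$, then $\nu|_\Omega$ is absolutely continuous.
\end{Theorem}

Thus a singular part of the IDS can only come from singular continuous spectrum. The eigenfunctions are only assumed to lie in $\ell^2$, and other spectral types may be present at the same energies.

We recall what was known. For $d=1$ and positive Lyapunov exponent, Goldstein and Schlag \cite{GS} obtained absolute continuity of the IDS for almost every frequency. At a fixed frequency, it was proved for the non-critical AMO by Avila and Damanik \cite{AD}, for its perturbations by Ge, Jitomirskaya and Zhao \cite{GJZ}, and for non-critical type I operators by Ge and Jitomirskaya \cite{GJ24}. Recently Ge and Jitomirskaya \cite{GJ26} treated all energies with positive Lyapunov exponent when $d=1$ and $\alpha$ is not exponentially well approximated by rationals.

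For general $d$, Wang, Xu, You and Zhou \cite{WXYZ} proved absolute continuity for Diophantine $\alpha$ and trigonometric polynomial $V$, above a coupling threshold that depends on $\alpha$. Their proof is a KAM scheme for the dual cocycle. Li, Wang, You and Zhou \cite{LWYZ} extended this to analytic $V$, and so answered Eliasson's question.

In summary, for general potentials these works need either one space dimension and a positive Lyapunov exponent, or a Diophantine frequency and a perturbative coupling. Theorem \ref{main} applies to whatever point spectrum is present, for instance at intermediate coupling on $\Z^d$ or next to a mobility edge. Combined with the localization theorems of \cite{Eli97,CSZ,GJ26}, it gives back the above results for Diophantine frequencies and positive Lyapunov exponent or large coupling. It gives no information where there are no eigenvalues, as in the Liouville cases of \cite{AD,GJ24}.

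\subsection{Long-range operators and Aubry duality}
Let $W(\theta)=\sum_j\hat W_je^{2\pi\ii\la j,\theta\ra}$ be a bounded real function on $\T^d$, and let
\begin{equation}\label{op-L}
(L_xu)_n=\sum_{j\in\Z^d}\hat W_ju_{n-j}+V(x+\la n,\alpha\ra)u_n,\qquad n\in\Z^d .
\end{equation}
Its Aubry dual is the one-dimensional operator
\begin{equation}\label{op-dual}
(\hat L_\theta v)_k=\sum_{l\in\Z}\hat V_lv_{k+l}+W(\theta+k\alpha)v_k,\qquad k\in\Z,\quad\theta\in\T^d .
\end{equation}

\begin{Theorem}\label{thm-long}
Let $V\in C^\omega(\T,\R)$ be non-constant. There is $\varepsilon_0=\varepsilon_0(V)>0$ such that the conclusions of Theorem \ref{main} hold for \eqref{op-L}, for all $d$ and all $\alpha\in\R^d$, in each of the following cases:
\begin{enumerate}
\item[(a)] $W$ is a non-constant trigonometric polynomial;
\item[(b)] $V$ is a trigonometric polynomial and $W\in L^\infty$;
\item[(c)] $\|W\|_\infty\le\varepsilon_0$.
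\end{enumerate}
\end{Theorem}

\begin{Remark}
Some condition of this kind is needed. Take $d=1$, $\alpha=1/2$, $V=e^{\cos2\pi x}$ and $W=\operatorname{sign}\cos2\pi\theta$. The Fourier transform turns $L_x$ into a direct integral of $2\times2$ matrices with eigenvalues $0$ and $2\cosh(\cos2\pi x)$, so $\nu^p$ has an atom. Analyticity is needed as well. By Sard's theorem, (c) fails for $W=0$ and any smooth $V$ whose derivative vanishes on a set of positive measure.
\end{Remark}

\begin{Remark}
For $d=1$ and analytic $W$, Bourgain \cite[Chapter 11]{B} proved localization for $\varepsilon W$ in place of $W$, at each phase and for almost every $\alpha$, when $|\varepsilon|$ is below a threshold independent of $\alpha$. By Fubini's theorem and (c), the IDS is absolutely continuous for almost every $\alpha$, again below a threshold independent of $\alpha$.
\end{Remark}

Aubry and Andr\'e \cite{AA} predicted that duality exchanges point spectrum and absolutely continuous spectrum. One direction of this principle is false: for Liouville frequencies, the dual of absolutely continuous spectrum can be singular continuous \cite{La}. The other direction was proved for the AMO by Gordon, Jitomirskaya, Last and Simon \cite{GJLS}, and used for cosine potentials with long-range hopping in \cite{BJ}. That proof depends on \eqref{op-dual} being a second order difference operator, through the results of Deift and Simon \cite{DS}. We prove this direction for all analytic potentials.

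\begin{Theorem}\label{thm-dual}
Assume one of (a)--(c) in Theorem \ref{thm-long}, and let $\Omega\subset\R$ be a Borel set.
\begin{enumerate}
\item If $L_x$ has pure point spectrum in $\Omega$ for almost every $x$, then $\hat L_\theta$ has purely absolutely continuous spectrum in $\Omega$ for almost every $\theta$.
\item If $L_x$ has an eigenvalue in $\Omega$ for a positive measure set of $x$, then $\hat L_\theta$ has non-trivial absolutely continuous spectrum in $\Omega$ for a positive measure set of $\theta$.
\end{enumerate}
\end{Theorem}

\subsection{Covariant families and an area law}
The theorems above use only two properties of the operators.

\begin{Definition}\label{def-cov}
A \emph{covariant analytic family} is a family of self-adjoint operators $H(x)=\sum_{k\in\Z}H_ke^{2\pi\ii kx}$, $x\in\T$, on $\mathcal K=\ell^2(\Z^d,\C^m)$ such that
\begin{equation}\label{cov}
M:=\sum_{k}\|H_k\|e^{h|k|}<\infty,\qquad T_n^*H(x)T_n=H(x+\la n,\alpha\ra)\quad(n\in\Z^d),
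\end{equation}
for some $h>0$ and $\alpha\in\R^d$. Here $(T_nu)_j=c_{n,j}u_{j-n}$, where the $c_{n,j}$ are constants of modulus one.
\end{Definition}

This includes Jacobi operators, operators on strips, and lattice operators in a constant magnetic field. Let $e_1,\dots,e_m$ be the standard basis of the fiber at the origin, let $\mu_{x,s}$ be the spectral measure of $H(x)$ and $e_s$, and put $\mu_x=\frac1m\sum_s\mu_{x,s}$. Define $\nu$ and $\nu^p$ by \eqref{def-nu}, and let
\[
\gamma(z)=\int\log|z-t|\,d\nu(t),\qquad \mathcal E=\{E\in\R:\gamma(E)=-\infty\}.
\]
The set $\mathcal E$ has logarithmic capacity zero and contains the atoms of $\nu$.

\begin{Theorem}\label{thm-gen}
For every covariant analytic family, the restriction of $\nu^p$ to $\R\setminus\mathcal E$ is absolutely continuous. Equivalently, if $S\subset\R\setminus\mathcal E$ has Lebesgue measure zero, then for almost every $x$ the operator $H(x)$ has no eigenvalue in $S$.
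\end{Theorem}

By Lemma \ref{lem-pot}, $\mathcal E$ is empty in the cases listed above. It is also empty for block Jacobi operators whose hopping matrix is not identically singular, such as those for which localization was proved in \cite{Kl}. When $\mathcal E$ is empty and the spectrum is a fixed set of measure zero, there are no eigenvalues for almost every phase. Such statements were proved for self-dual models in \cite{GJLS,AJM}, using the form of the dual equation.

Theorem \ref{thm-gen} also says that eigenvalues move with non-zero speed. For \eqref{op-L}, this speed is the group velocity of the dual Bloch wave.

\begin{Corollary}\label{cor}
Let $H(x)u(x)=\lambda(x)u(x)$ for $x$ in a measurable set $X$, where $u$ and $\lambda$ are measurable, $\|u(x)\|=1$ and $\lambda(x)\notin\mathcal E$. Then $\la u(x),\partial_xH(x)u(x)\ra\ne0$ for almost every $x\in X$.
\end{Corollary}

The main tool is an estimate for matrix functions of one variable. For a Hilbert space $\mathcal G$, let $P$ be the projection of $L^2(\T,\mathcal G)$ onto the Fourier modes $k\ge0$. We identify an operator-valued function with the corresponding multiplication operator, and write $\|\cdot\|_1$ for the trace norm.

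\begin{Theorem}[Area law]\label{thm-area}
Let $A(x)=\sum_kA_ke^{2\pi\ii kx}$ be a Hermitian $p\times p$ matrix function with $\sum_k\|A_k\|e^{h|k|}\le M$. Then for all $z=E+\ii\eta$ with $\eta>0$,
\[
\eta\,\big\|[P,(A-z)^{-1}]\big\|_1\le C(h)\Big(p+\int_\T\log\frac{(M+|z|)^p}{|\det(A(x)-z)|}\,dx\Big).
\]
\end{Theorem}

The bound is linear in $p$, and it does not deteriorate as $\eta\to0$ if the determinant term stays bounded. In Fourier space, $P$ cuts a chain into two halves, and the theorem bounds the coupling across the cut at every energy resolution. For a trigonometric polynomial of degree $\ell$, the commutator has rank at most $2\ell p$ and the left side is at most $2\ell p$. In general, Theorem \ref{thm-area} takes over the role of the finite-dimensional center dynamics of \cite{GJ24,GJ26,LWYZ}, where the commutator with $P$ appears as a current.

We now outline the proof of Theorem \ref{thm-gen}. Let $\lambda(x)$ be a measurable choice of eigenvalue, and let $f_z(t)=\eta^2/((t-E)^2+\eta^2)$. Compressing the area law to the corresponding eigenvectors gives, on a set $X$ of positive measure,
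\[
|f_z(\lambda(x))-f_z(\lambda(x'))|\le|x-x'|\,(g_z(x)+g_z(x')),\qquad\textstyle\int g_z\le C,
\]
with $C$ independent of $z$. If $\lambda(X)$ were a null set, all the variation of $f_z\circ\lambda$ would occur across the holes of $X$. Near a density point the holes are small, and the inequality charges this variation once at each of many scales. So $f_z\circ\lambda$ is almost constant there, uniformly in $z$, and $\lambda$ must be constant.

Two classical facts suggested this argument, although we do not use them. One is Peller's description of trace class Hankel operators \cite{Pe}. The other is that Haj\l asz's pointwise inequality \cite{Haj} with $g\in L^1$ places the derivative in the Hardy space, as shown by Koskela and Saksman \cite{KS}. The argument needs the phase to be one-dimensional, and we make no claim for potentials on $\T^b$ with $b\ge2$.

\section{Preliminaries}

Inner products are linear in the second argument. We write $|X|$ for Lebesgue measure or cardinality, and $\chi_B$ for the indicator function of a set $B$. Throughout, $z=E+\ii\eta$ with $\eta>0$, and
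\[
f_z(t)=\frac{\eta^2}{(t-E)^2+\eta^2}=\Im\frac{\eta}{t-z}.
\]

\subsection{Trace class operators}
We use three standard facts \cite{Si}. The last two follow from the singular value expansion $Y=\sum_js_j\la\zeta_j,\cdot\ra\xi_j$.
\begin{enumerate}
\item[(T1)] If $Y_j\to Y$ weakly, then $\|Y\|_1\le\liminf\|Y_j\|_1$.
\item[(T2)] If $\sum_nJ_nJ_n^*\le1$, then $\sum_n\|J_n^*YJ_n\|_1\le\|Y\|_1$. Indeed, $\sum_n\|J_n^*\xi_j\|\,\|J_n^*\zeta_j\|\le1$ for each $j$.
\item[(T3)] If $Y$ is trace class on $L^2(\T)$, its kernel satisfies $|Y(x,x')|\le k(x)+k(x')$ almost everywhere, where $k=\frac12\sum_js_j(|\xi_j|^2+|\zeta_j|^2)$. Moreover $\int k=\|Y\|_1$.
\end{enumerate}

\subsection{Finite volume approximation}
For finite $\Lambda\subset\Z^d$, let $H_\Lambda(x)$ be the compression of $H(x)$ to $\ell^2(\Lambda,\C^m)$. For a continuous function $\phi$ on $\R$, we extend $\phi(H_\Lambda(x))$ by zero to $\mathcal K$. If every finite set is eventually contained in $\Lambda_j$, then
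\begin{equation}\label{strong}
\phi(H_{\Lambda_j}(x))\to\phi(H(x))\quad\text{strongly}.
\end{equation}
This is clear for polynomials, and the general case follows by uniform approximation. By covariance,
\begin{equation}\label{cov-box}
T_n^*H_\Lambda(x)T_n=H_{\Lambda-n}(x+\la n,\alpha\ra).
\end{equation}
Hence $\int\tr\phi(H_\Lambda(x))\,dx=\sum_{n\in\Lambda}\sum_s\int\la e_s,\phi(H_{\Lambda-n}(x))e_s\ra\,dx$. Most sites of a large cube are far from its boundary, so \eqref{strong} with $\phi(t)=\log|t-z|$ gives, along growing cubes,
\begin{equation}\label{thouless}
\frac1{m|\Lambda|}\int_\T\log|\det(H_\Lambda(x)-z)|\,dx\to\gamma(z).
\end{equation}
For a Laurent matrix $(A_{k-l})$ on $\Z$, the same argument gives Szeg\H{o}'s limit formula, with limit $\frac1p\int\log|\det(A(x)-z)|\,dx$.

We also note two monotone limits as $\eta\downarrow0$. First, $\gamma(E+\ii\eta)\downarrow\gamma(E)$. Second, $f_{E+\ii\eta}\downarrow\chi_{\{E\}}$. The second shows that $(x,E)\mapsto\mu_{x,s}(\{E\})$ is upper semicontinuous. In particular $\nu^p$ is a well-defined Borel measure.

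\subsection{Aubry duality}
Define unitary operators on $L^2(\T,\mathcal K)$ by
\begin{equation}\label{def-S}
(S_nu)(x)=T_nu(x+\la n,\alpha\ra).
\end{equation}
They commute with $P$ and with $H$. For the model \eqref{op-L} we have $m=1$ and $c_{n,j}=1$. As in \cite{CD,GJLS}, the formula
\[
(\mathcal Uu)_k(\theta)=\sum_{n\in\Z^d}\int_\T u_n(x)\,e^{2\pi\ii kx}e^{2\pi\ii\la n,\theta+k\alpha\ra}\,dx
\]
defines a unitary map from $L^2(\T,\ell^2(\Z^d))$ onto $L^2(\T^d,\ell^2(\Z))$. Direct computation gives
\begin{equation}\label{duality}
(\mathcal ULu)(\theta)=\hat L_\theta(\mathcal Uu)(\theta),\qquad(\mathcal US_nu)(\theta)=e^{2\pi\ii\la n,\theta\ra}(\mathcal Uu)(\theta).
\end{equation}
Duality is used only in the proof of Theorem \ref{thm-dual}.

\section{Preparation lemmas}

\subsection{Finiteness of the logarithmic potential}
The three parts of the next lemma follow Craig and Simon \cite{CS}, Herman \cite{Her}, and Sorets and Spencer \cite{SS}, respectively. We write $H(x)_{j,j'}$ for the $m\times m$ blocks of $H(x)$.

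\begin{Lemma}\label{lem-pot}
The set $\mathcal E$ is empty in each of the following cases.
\begin{enumerate}
\item[(a)] There is a finite set $D\ni0$ such that $H(x)_{j,j'}=0$ for $j-j'\notin D$, and $\det H(x)_{n_0,0}\not\equiv0$ for some vertex $n_0\ne0$ of the convex hull of $D$.
\item[(b)] $H(x)=L_x$, and $V$ is a non-constant trigonometric polynomial.
\item[(c)] $H(x)=L_x$, $V$ is non-constant, and $\|W\|_\infty\le\varepsilon_0(V)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
It suffices to bound $\gamma(E+\ii\eta)$ from below as $\eta\downarrow0$. We use \eqref{thouless}.

(a) Choose a linear functional $\omega$ that is injective on $\Z^d$ and attains its maximum over $D$ at $n_0$. Order a cube $\Lambda$ by $\omega$. Then the matrix $((H(x)-z)_{j+n_0,j'})_{j,j'\in\Lambda}$ is block triangular. Up to factors of modulus one, its diagonal blocks are $H(x+\la j,\alpha\ra)_{n_0,0}$.

This matrix is a submatrix of $H_{\Lambda'}(x)-z$, where $\Lambda'$ is the cube $\Lambda$ enlarged by $|n_0|_\infty$. So its determinant is bounded by the product of the $m|\Lambda|$ largest singular values of $H_{\Lambda'}(x)-z$. The remaining singular values are at least $\eta$. Therefore
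\[
|\det(H_{\Lambda'}(x)-z)|\ge\eta^{m|\Lambda'\setminus\Lambda|}\prod_{j\in\Lambda}|\det H(x+\la j,\alpha\ra)_{n_0,0}|.
\]
Since $|\Lambda'\setminus\Lambda|=o(|\Lambda|)$, we get $\gamma(z)\ge\frac1m\int\log|\det H(x)_{n_0,0}|\,dx$. The integral is finite by analyticity.

(b) Let $\ell\ge1$ be the degree of $V$, and let $\zeta=e^{2\pi\ii x}$. Then $\zeta^{\ell|\Lambda|}\det(H_\Lambda(x)-z)$ is a polynomial in $\zeta$ whose constant term has modulus $|\hat V_\ell|^{|\Lambda|}$. By subharmonicity, $\gamma(z)\ge\log|\hat V_\ell|$.

(c) Fix $h$ with $\sum|\hat V_k|e^{h|k|}<\infty$. The function
\[
E\mapsto\sup_{0<y\le h/4\pi}\ \min_{x\in\T}|V(x+\ii y)-E|
\]
is continuous and tends to infinity with $|E|$. It is positive, because $V-E$ has isolated zeros. Choose $\varepsilon_0$ so that it exceeds $3\varepsilon_0$ everywhere. Given $E$, choose $y_0\in(0,h/4\pi]$ with $\min_x|V(x+\ii y_0)-E|\ge3\varepsilon_0$.

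The function $\Phi(y)=|\Lambda|^{-1}\int\log|\det(H_\Lambda(x+\ii y)-z)|\,dx$ is convex and at most $\log(M+|z|)$ on $[0,h/2\pi]$. If $\eta\le\varepsilon_0$, all singular values of $H_\Lambda(x+\ii y_0)-z$ are at least $\varepsilon_0$. Hence
\[
\Phi(0)\ge2\Phi(y_0)-\Phi(2y_0)\ge2\log\varepsilon_0-\log(M+|z|).\qedhere
\]
\end{proof}

\subsection{Functions with null image}
For a bounded open set $O\subset\R$, let $O^*$ be the union of all open intervals $Q$ with $|Q\cap O|>|Q|/4$. Then $O^*$ is open and contains $O$. A compact subset of $O^*$ can be covered by finitely many such intervals with overlap at most two, so $|O^*|\le8|O|$. Moreover,
\begin{equation}\label{density}
|Q\cap O|\le|Q|/4\quad\text{for every interval $Q$ with an endpoint outside }O^*.
\end{equation}
Otherwise a slight enlargement of $Q$ would put that endpoint in $O^*$.

\begin{Lemma}\label{lem-real}
Let $I$ be a compact interval, $X\subset I$ a compact set, and $N\ge1$ an integer with $|I\setminus X|\le8^{-N}|I|/2$. Then there is a set $X_*\subset X$ with $|X_*|\ge|I|/2$ and the following property.

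Suppose that $F:X\to\R$ is continuous, $|F(X)|=0$, and
\begin{equation}\label{haj}
|F(x)-F(x')|\le|x-x'|\,(g(x)+g(x'))\quad\text{for a.e. }(x,x')\in X\times X,
\end{equation}
where $0\le g\in L^1(X)$. Then for all $q,q'\in X_*$,
\[
|F(q)-F(q')|\le\frac{28}N\int_Xg .
\]
\end{Lemma}

The set $X_*$ does not depend on $F$ or $g$. This will be essential.

\begin{proof}
Let $O_0=\operatorname{int}I\setminus X$, $O_{j+1}=O_j^*$ and $X_*=\operatorname{int}I\setminus O_N$. Then $X_*\subset X$, and $|O_N|\le|I|/2$.

Fix $q<q'$ in $X_*$ and $0\le j<N$. The set $[q,q']\setminus O_{j+1}$ is a compact subset of $X$ containing $q$ and $q'$. Let $(a,b)$ be one of its complementary intervals in $[q,q']$. Put $\ell=b-a$ and $Z=(a,b)\setminus O_j$, so that $Z\subset X\cap(O_{j+1}\setminus O_j)$. We claim that
\begin{equation}\label{one-gap}
|F(a)-F(b)|\le28\int_Zg .
\end{equation}

For $i\ge0$, let $Z_i=Z\cap(a+2^{-i-1}\ell,a+2^{-i}\ell)$. Since $a\notin O_{j+1}$, we may apply \eqref{density} to $(a,a+2^{-i}\ell)$, which gives $|Z_i|\ge2^{-i-2}\ell$. Let $F_i$ be the mean of $F$ over $Z_i$. Averaging \eqref{haj} over $Z_i\times Z_{i+1}$, we get
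\[
|F_i-F_{i+1}|\le4\int_{Z_i}g+8\int_{Z_{i+1}}g .
\]
By continuity $F_i\to F(a)$, so $|F(a)-F_0|\le12\int_Zg$.

Starting from $b$, we obtain in the same way $|F(b)-F_0'|\le12\int_Zg$. Here $F_0'$ is the mean of $F$ over $Z_0'=Z\cap(a,a+\ell/2)$, and $|Z_0'|\ge\ell/4$. Finally, averaging \eqref{haj} over $Z_0\times Z_0'$ gives $|F_0-F_0'|\le4\int_Zg$. This proves \eqref{one-gap}.

Extend $F$ from $[q,q']\setminus O_{j+1}$ to $[q,q']$, linearly on each complementary interval. The extension is continuous, so it takes all values between $F(q)$ and $F(q')$. Since $|F(X)|=0$, almost all of these values are taken on the complementary intervals. Hence
\[
|F(q)-F(q')|\le\sum_{(a,b)}|F(a)-F(b)|\le28\int_{X\cap(O_{j+1}\setminus O_j)}g .
\]
The sets $O_{j+1}\setminus O_j$ are disjoint. Summing over $j=0,\dots,N-1$ completes the proof.
\end{proof}

\section{The area law}

In this section we prove Theorem \ref{thm-area}. We conjugate the Laurent matrix of $A$ by exponential weights. A linear weight amounts to complexifying the phase, as in \cite{Her,Av}, and its effect on a determinant is easy to bound. A weight with a single jump detects the commutator with $P$. A superadditivity property connects the two.

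\subsection{A weighted determinant}
Let $\hat A=(A_{k-l})_{1\le k,l\le N}$, acting on $(\C^p)^N$, and put $D=\hat A-E$. A vector $\varphi\in\R^N$ acts on $(\C^p)^N$ by multiplying the $k$-th block by $\varphi_k$. Let $D_\varphi=e^{\varphi}De^{-\varphi}$, and define
\[
\Psi(\varphi)=\frac12\log\frac{\det(\eta^2+D_\varphi^*D_\varphi)}{\det(\eta^2+D^2)},\qquad
\Gamma_N=\frac1N\log\frac{(M+|z|)^{Np}}{|\det(\hat A-z)|}\ge0 .
\]
Clearly $\Psi(0)=0$, and $\Psi$ does not change if a constant is added to $\varphi$. Since $D_{-\varphi}=D_\varphi^*$, the function $\Psi$ is even.

\begin{Lemma}\label{lem-psi}
The function $\Psi$ has the following properties.
\begin{enumerate}
\item If $|\varphi_{k+1}-\varphi_k|\le h$ for all $k$, then $\Psi(\varphi)\le N\Gamma_N$.
\item $|\Psi(\varphi)-\Psi(\varphi')|\le p\sum_k|\varphi_k-\varphi'_k|$.
\item If $u,v\in\R^N$ are non-decreasing in $k$, then $\Psi(u+v)\ge\Psi(u)+\Psi(v)$.
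\end{enumerate}
\end{Lemma}

\begin{proof}
In (1), we have $\|e^\varphi\hat Ae^{-\varphi}\|\le\sum_k\|A_k\|e^{h|k|}\le M$. So $\eta^2+D_\varphi^*D_\varphi\le(M+|z|)^2$, while $\det(\eta^2+D^2)=|\det(\hat A-z)|^2$.

For (2) and (3), consider the isometry
\[
\mathcal V=\begin{pmatrix}\eta\\ D\end{pmatrix}(\eta^2+D^2)^{-1/2}:\ (\C^p)^N\to(\C^p)^N\oplus(\C^p)^N .
\]
Let $Q_k$ be the projection of rank $2p$ onto the $k$-th block of both summands. Put
\[
B_k=\mathcal V^*Q_k\mathcal V\ge0,\qquad B(\varphi)=\sum_ke^{2\varphi_k}B_k .
\]
Since $\eta^2e^{2\varphi}+De^{2\varphi}D=e^\varphi(\eta^2+D_\varphi^*D_\varphi)e^\varphi$, we have
\begin{equation}\label{psi-B}
\Psi(\varphi)=\frac12\log\det B(\varphi)-p\sum_k\varphi_k .
\end{equation}

The matrices $C_k=e^{2\varphi_k}B^{-1/2}B_kB^{-1/2}$ satisfy $0\le C_k\le1$ and have rank at most $2p$. Differentiating \eqref{psi-B} gives
\[
\partial_k\Psi=\tr C_k-p\in[-p,p],\qquad\partial_k\partial_l\Psi=-2\tr(C_kC_l)\le0\quad(k\ne l).
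\]
The first formula proves (2). The second is the negative correlation property of determinantal measures, see \cite{Ly}.

Because $\Psi$ is invariant under adding constants, the rows of its Hessian sum to zero. So for non-decreasing $u$ and $v$,
\[
\sum_{k,l}(\partial_k\partial_l\Psi)\,u_kv_l=-\frac12\sum_{k\ne l}(\partial_k\partial_l\Psi)\,(u_k-u_l)(v_k-v_l)\ge0 .
\]
Evaluating at $su+tv$ and integrating over $(s,t)\in[0,1]^2$, we obtain (3).
\end{proof}

\subsection{Weights with one jump}
For $a\ge1$, let $\one_a\in\R^N$ be the indicator of $\{k\ge a\}$, which is zero if $a>N$. Let $P_a$ be the corresponding projection in $(\C^p)^N$, and let $\tilde P_a=P_a\oplus P_a$. Denote the eigenvalues of $R_a=\mathcal V^*\tilde P_a\mathcal V$ by $r_{a,j}\in[0,1]$, and put
\[
\sigma_{a,j}=\sqrt{r_{a,j}(1-r_{a,j})}\in[0,1/2].
\]

\begin{Lemma}\label{lem-jump}
For all $s\in\R$,
\[
\Psi(s\one_a)=\frac14\sum_j\log\big(1+4\sigma_{a,j}^2\sinh^2s\big),\qquad
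\eta\,\big\|[P_a,(\hat A-z)^{-1}]\big\|_1\le4\sum_j\sigma_{a,j}.
\]
\end{Lemma}

\begin{proof}
We have $B(s\one_a)=1-R_a+e^{2s}R_a$. Add \eqref{psi-B} at $s\one_a$ and at $-s\one_a$. Since $\Psi$ is even and
\[
(1-r+re^{2s})(1-r+re^{-2s})=1+4r(1-r)\sinh^2s,
\]
the first formula follows.

Let $\Pi=\mathcal V\mathcal V^*$. The operator $G=(1-\Pi)\tilde P_a\mathcal V$ satisfies $G^*G=R_a-R_a^2$, so its singular values are the $\sigma_{a,j}$. Since $[\tilde P_a,\Pi]=G\mathcal V^*-\mathcal VG^*$, we get $\|[\tilde P_a,\Pi]\|_1\le2\sum_j\sigma_{a,j}$. The blocks in the first row of $\Pi$ are
\[
\Pi_{11}=\eta^2(\eta^2+D^2)^{-1},\qquad\Pi_{12}=\eta D(\eta^2+D^2)^{-1},
\]
and $\eta(\hat A-z)^{-1}=\Pi_{12}+\ii\Pi_{11}$. This gives the second formula.
\end{proof}

\subsection{Proof of Theorem \ref{thm-area}}
Fix an integer $t\ge1$. For $1\le a\le N$, consider the ramp
\[
\rho_a=h(\one_a+\one_{a+1}+\dots+\one_{a+t-1}).
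\]
It is non-decreasing. The sum of the $\rho_a$ over one residue class of $a$ modulo $t$ has increments at most $h$. Applying Lemma \ref{lem-psi}(3) and (1) to each class, we obtain
\[
\sum_{a=1}^N\Psi(\rho_a)\le tN\Gamma_N .
\]
The $\ell^1$ distance from $\rho_a$ to $ht\one_a$ is at most $ht^2/2$. By Lemma \ref{lem-psi}(2) and Lemma \ref{lem-jump},
\begin{equation}\label{log-sum}
\frac1N\sum_{a=1}^N\sum_j\log\big(1+4\sigma_{a,j}^2\sinh^2(ht)\big)\le4t\Gamma_N+2pht^2 .
\end{equation}

Next, for $0\le\sigma\le1/2$ we have
\begin{equation}\label{elem}
\sigma\le3e^h\sum_{t\ge1}e^{-ht}\log\big(1+4\sigma^2\sinh^2(ht)\big).
\end{equation}
To see this, let $\sigma>0$ and let $t\ge1$ be the least integer with $2\sigma\sinh(ht)\ge1$. For this $t$, the logarithm is at least $\log2>1/2$. By minimality, $\sigma e^{h(t-1)}\le2\sigma\sinh(h(t-1))+\sigma\le3/2$. So this term alone gives \eqref{elem}.

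Combining \eqref{log-sum}, \eqref{elem} and Lemma \ref{lem-jump}, we find
\[
\frac1N\sum_{a=1}^N\eta\,\big\|[P_a,(\hat A-z)^{-1}]\big\|_1\le C(h)(p+\Gamma_N).
\]
Let $N$ be a multiple of $4$. There is $a_N\in[N/4,3N/4]$ whose term is at most $2C(h)(p+\Gamma_N)$. Translate the indices so that $a_N$ becomes $0$. Then $\hat A$ is the compression of the Laurent matrix of $A$ to an interval containing $(-N/4,N/4)$.

By \eqref{strong}, these commutators converge strongly to $[P,(A-z)^{-1}]$ as $N\to\infty$. By Szeg\H{o}'s formula, $\Gamma_N$ converges to the integral in the theorem. Now (T1) completes the proof. \qed

\section{Regularity of eigenvalues in the phase}

Let $H$ be a covariant analytic family, and let $e$ be one of $e_1,\dots,e_m$. Let $X_0\subset\T$ be a Borel set and $\lambda:X_0\to\R$ a Borel function. Define
\begin{equation}\label{def-psi}
\psi(x)=\chi_{\{\lambda(x)\}}(H(x))\,e\quad(x\in X_0),\qquad\psi(x)=0\quad(x\notin X_0).
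\end{equation}
On $X_0$, $\psi(x)$ is the limit of $f_{\lambda(x)+\ii\eta}(H(x))e$ as $\eta\downarrow0$, so $\psi$ is Borel. We set $\lambda=0$ off $X_0$. Then $H(x)\psi(x)=\lambda(x)\psi(x)$ for all $x$.

\subsection{A Bessel inequality}
For $n\in\Z^d$, let $\psi_n(x)=T_n\psi(x+\la n,\alpha\ra)$. Define $J,J_n:L^2(\T)\to L^2(\T,\mathcal K)$ by
\[
(Ja)(x)=a(x)\psi(x),\qquad(J_na)(x)=a(x)\psi_n(x).
\]
With $(\tau_na)(x)=a(x+\la n,\alpha\ra)$, we have
\begin{equation}\label{SJ}
S_nJ=J_n\tau_n .
\end{equation}
The vectors $\psi_n(x)$ need not be orthogonal, since eigenvalues may be degenerate. The choice \eqref{def-psi} provides a substitute.

\begin{Lemma}\label{lem-bessel}
$\sum_{n\in\Z^d}J_nJ_n^*\le1$.
\end{Lemma}

\begin{proof}
Fix $x$, and let $\lambda_n=\lambda(x+\la n,\alpha\ra)$. By covariance, $\psi_n(x)$ is either $0$ or $\chi_{\{\lambda_n\}}(H(x))T_ne$. The vectors $T_ne$ are orthonormal. For $v\in\mathcal K$, grouping the indices $n$ by the value of $\lambda_n$ gives
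\[
\sum_n|\la\psi_n(x),v\ra|^2\le\sum_{t}\sum_{n:\lambda_n=t}\big|\la T_ne,\chi_{\{t\}}(H(x))v\ra\big|^2\le\sum_t\|\chi_{\{t\}}(H(x))v\|^2\le\|v\|^2 .
\]
Since $(J_n^*u)(x)=\la\psi_n(x),u(x)\ra$, the lemma follows by integrating in $x$.
\end{proof}

\subsection{The pointwise inequality}

\begin{Proposition}\label{prop-haj}
For every $z$ with $\Im z>0$, there is a function $k_z\ge0$ on $\T$ such that
\[
\int_\T k_z\le C(h,d,m)\big(1+\log(M+|z|)-\gamma(z)\big)
\]
and, for almost every $(x,x')\in\T^2$,
\[
|f_z(\lambda(x))-f_z(\lambda(x'))|\,|\la\psi(x),\psi(x')\ra|\le\|x-x'\|_\T\,(k_z(x)+k_z(x')).
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: the operator $K=J^*[P,f_z(H)]J$ is trace class.}
Let $\Lambda=[-2R,2R]^d\cap\Z^d$ and $Y_\Lambda=[P,f_z(H_\Lambda)]$. We apply Theorem \ref{thm-area} to $H_\Lambda(x)$, with $p=m|\Lambda|$. Since $f_z(H_\Lambda)$ is the imaginary part of $\eta(H_\Lambda-z)^{-1}$, formula \eqref{thouless} gives
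\begin{equation}\label{Y-bound}
\limsup_{R\to\infty}\frac{\|Y_\Lambda\|_1}{|\Lambda|}\le mC(h)\big(1+\log(M+|z|)-\gamma(z)\big).
\end{equation}

By \eqref{cov-box}, and because $S_n$ commutes with $P$, we have $S_n^*Y_\Lambda S_n=Y_{\Lambda-n}$. By \eqref{SJ}, the operator $J^*Y_{\Lambda-n}J$ is therefore unitarily equivalent to $J_n^*Y_\Lambda J_n$. Lemma \ref{lem-bessel} and (T2) give
\[
\sum_{|n|_\infty\le R}\|J^*Y_{\Lambda-n}J\|_1\le\|Y_\Lambda\|_1 .
\]
So there is $n_R$ with $|n_R|_\infty\le R$ whose term is at most $2^d\|Y_\Lambda\|_1/|\Lambda|$.

The cube $\Lambda-n_R$ contains $[-R,R]^d\cap\Z^d$. By \eqref{strong} and dominated convergence, $J^*Y_{\Lambda-n_R}J\to K$ strongly. By (T1), $\|K\|_1$ is at most $2^d$ times the right side of \eqref{Y-bound}.

\emph{Step 2: the kernel of $K$.}
Let $F$ and $Z$ denote multiplication by $F(x)=f_z(\lambda(x))$ and by $e^{2\pi\ii x}$. Since $f_z(H)J=JF$, we have $K=[\mathcal P,F]$, where $\mathcal P=J^*PJ$.

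On $L^2(\T,\mathcal K)$, the commutator $[P,Z]$ maps $u$ to the constant function $\int e^{2\pi\ii x'}u(x')\,dx'$. Since $ZJ=JZ$, the operator $[\mathcal P,Z]$ has the bounded kernel $\la\psi(x),\psi(x')\ra e^{2\pi\ii x'}$.

The operators $F$ and $Z$ commute, so $[K,Z]=[[\mathcal P,Z],F]$. Both sides are Hilbert--Schmidt. Comparing their kernels, we get almost everywhere
\[
K(x,x')\big(e^{2\pi\ii x'}-e^{2\pi\ii x}\big)=\la\psi(x),\psi(x')\ra\,e^{2\pi\ii x'}\big(F(x')-F(x)\big).
\]
The proposition follows with $k_z=2\pi k$, where $k$ is the function given by (T3) for $K$.
\end{proof}

\section{Proof of main results}

\subsection{Proof of Theorem \ref{thm-gen}}
We first check that the two statements are equivalent. Every null subset of $\R\setminus\mathcal E$ lies in a Borel null subset of $\R\setminus\mathcal E$, so let $S$ be Borel. If $H(x)$ has no eigenvalue in $S$ for almost every $x$, then $\nu^p(S)=0$. Conversely, suppose that $\nu^p(S)=0$. Then for almost every $x$, none of the measures $\mu_{x+\la n,\alpha\ra,s}$ has an atom in $S$. These are the spectral measures of $H(x)$ for the basis $\{T_ne_s\}$, so $H(x)$ has no eigenvalue in $S$.

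Suppose now that $S\subset\R\setminus\mathcal E$ is a Borel null set with $\nu^p(S)>0$. By inner regularity, we may assume that $S$ is a compact subset of $[-M,M]$ and that $\gamma\ge-A$ on $S$ for some constant $A$.

\emph{Step 1: choice of an eigenvalue branch.}
For $1\le s\le m$ and $w>0$, the set
\[
\{(x,E)\in\T\times S:\ \mu_{x,s}(\{E\})\ge w\}
\]
is compact, by upper semicontinuity. Since $\nu^p(S)>0$, its projection $X_0\subset\T$ has positive measure for some $s$ and $w$. For $x\in X_0$, let $\lambda(x)$ be the largest $E$ in the fiber over $x$. This function is upper semicontinuous on $X_0$, hence Borel.

Define $\psi$ by \eqref{def-psi} with $e=e_s$. Then $\|\psi(x)\|^2\ge w$ on $X_0$. By Lusin's theorem, there is a compact set $X_1\subset X_0$ of positive measure on which $\lambda$ and $\psi$ are continuous.

\emph{Step 2: choice of an interval.}
Call $z$ \emph{admissible} if $\Re z\in S$ and $0<\Im z\le2M$. For such $z$, we have $|z|\le3M$ and $\gamma(z)\ge\gamma(\Re z)\ge-A$. So the functions of Proposition \ref{prop-haj} satisfy $\int k_z\le C_1$, with $C_1$ independent of $z$. Fix an integer $N>112C_1/w$.

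Let $I$ be a short compact interval centered at a density point of $X_1$, and let $X=X_1\cap I$. We regard $I$ as an interval of $\R$. If $I$ is short enough, then
\[
|I\setminus X|\le8^{-N}|I|/2,\qquad|\la\psi(x),\psi(x')\ra|\ge w/2\quad(x,x'\in X).
\]
Let $X_*$ be the set given by Lemma \ref{lem-real}.

\emph{Step 3: $\lambda$ is constant on $X_*$.}
Let $z$ be admissible, and let $F=f_z\circ\lambda$ on $X$. This function is continuous. Its image is a null set, because $\lambda(X)\subset S$ and $f_z$ is Lipschitz. By Proposition \ref{prop-haj}, it satisfies \eqref{haj} with $g=2k_z/w$. Lemma \ref{lem-real} gives
\begin{equation}\label{osc}
|f_z(\lambda(q))-f_z(\lambda(q'))|\le\frac{56C_1}{wN}<\frac12\qquad(q,q'\in X_*).
\end{equation}
Suppose that $\lambda(q)\ne\lambda(q')$ for some $q,q'\in X_*$. The point $z=\lambda(q)+\ii|\lambda(q)-\lambda(q')|$ is admissible. For this $z$ we have $f_z(\lambda(q))=1$ and $f_z(\lambda(q'))=1/2$, contrary to \eqref{osc}.

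Thus $\lambda$ equals a constant $E_0\in S$ on $X_*$. It follows that $\nu(\{E_0\})\ge w|X_*|/m>0$, and so $\gamma(E_0)=-\infty$. This contradicts $S\cap\mathcal E=\emptyset$. \qed

\subsection{Proof of Theorems \ref{main} and \ref{thm-long}}
The operators \eqref{op-H} and \eqref{op-L} are covariant analytic families with $m=1$. For \eqref{op-H}, and in case (a) of Theorem \ref{thm-long}, Lemma \ref{lem-pot}(a) applies. Cases (b) and (c) are covered by the corresponding parts of that lemma. So $\mathcal E=\emptyset$, and $\nu^p$ is absolutely continuous by Theorem \ref{thm-gen}.

Suppose that there is almost surely no singular continuous spectrum in $\Omega$, and let $S\subset\Omega$ be a Borel null set. Then $\mu_x(S)=\mu_x^{pp}(S)$ for almost every $x$. Hence $\nu(S)=\nu^p(S)=0$. \qed

\subsection{Proof of Theorem \ref{thm-dual}}
The set $\{(x,E)\in\T\times\Omega:\mu_x(\{E\})>0\}$ is Borel and has countable fibers over $\T$. By the Lusin--Novikov theorem, it is the union of the graphs of countably many Borel functions $\lambda^{(i)}:X^{(i)}\to\Omega$.

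Fix one of them, call it $\lambda:X_0\to\Omega$, and define $\psi$, $J$ and $J_n$ as in Section 5. Let $a\in L^2(\T)$ vanish off $X_0$, and put
\[
\sigma(B)=\int_{X_0}\chi_B(\lambda(x))\,|a(x)|^2\,dx .
\]
By Theorem \ref{thm-long}, the measure $\sigma$ is absolutely continuous. It is carried by $\Omega$.

Let $\sigma_\theta$ be the spectral measure of $\hat L_\theta$ and the vector $(\mathcal UJa)(\theta)$. Fix an interval $B$, and let $b=(\chi_B\circ\lambda)\,a$, so that $\chi_B(L)Ja=Jb$. Let $c(\theta)=\sum c_ne^{2\pi\ii\la n,\theta\ra}$ be a trigonometric polynomial. By \eqref{duality}, \eqref{SJ} and Lemma \ref{lem-bessel},
\[
\int_{\T^d}|c(\theta)|^2\sigma_\theta(B)\,d\theta=\Big\|\sum_nc_nJ_n\tau_nb\Big\|^2\le\sum_n|c_n|^2\|b\|^2=\sigma(B)\int_{\T^d}|c(\theta)|^2\,d\theta .
\]
Taking for $|c|^2$ the translates of the Fej\'er kernels, we get $\sigma_\theta(B)\le\sigma(B)$ for almost every $\theta$. Using all intervals with rational endpoints, we conclude that $\sigma_\theta\le\sigma$ for almost every $\theta$.

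Let $\mathcal A$ be the set of $u\in L^2(\T,\ell^2(\Z^d))$ such that $(\mathcal Uu)(\theta)$ lies in the absolutely continuous subspace of $\hat L_\theta$ for almost every $\theta$. It is a closed subspace, and it is invariant under the $S_n$ by \eqref{duality}. We have just shown that it contains the range of $J$. By \eqref{SJ}, it contains the range of every $J_n$, for every $\lambda^{(i)}$.

Under the assumption of (2), some $X^{(i)}$ has positive measure. Take $a=\chi_{X^{(i)}}$. Then $Ja\ne0$, so $\sigma_\theta\ne0$ for a positive measure set of $\theta$. This proves (2).

For (1), let $u$ lie in the range of $\chi_\Omega(L)$ and be orthogonal to the ranges of all these $J_n$. If $t\in\Omega$ and $\chi_{\{t\}}(L_x)\delta_n\ne0$, then $t=\lambda^{(i)}(x+\la n,\alpha\ra)$ for some $i$. Hence, for almost every $x$, the vector $u(x)$ is orthogonal to $\chi_{\{t\}}(L_x)\delta_n$ for all $t\in\Omega$ and all $n$. Since the spectrum in $\Omega$ is pure point, $u=0$.

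The ranges of the $J_n$ lie in the range of $\chi_\Omega(L)$, so they span a dense subspace of it. Therefore $\mathcal A$ contains the range of $\chi_\Omega(L)$. By \eqref{duality}, for every $k\in\Z$ and almost every $\theta$, the vector $\chi_\Omega(\hat L_\theta)\delta_k$ lies in the absolutely continuous subspace of $\hat L_\theta$. This proves (1). \qed

\subsection{Proof of Corollary \ref{cor}}
Suppose that $\la u(x),\partial_xH(x)u(x)\ra=0$ on a set of positive measure. By Lusin's theorem, it contains a compact set $X_1$ of positive measure on which $u$ and $\lambda$ are continuous. For $x,x'\in X_1$,
\[
(\lambda(x')-\lambda(x))\la u(x),u(x')\ra=\la u(x),(H(x')-H(x))u(x')\ra=o(|x'-x|),
\]
uniformly as $|x'-x|\to0$. Also $\la u(x),u(x')\ra\to1$ uniformly. Covering $X_1$ by short intervals, we see that $S=\lambda(X_1)$ has measure zero. But $S\cap\mathcal E=\emptyset$, and $H(x)$ has an eigenvalue in $S$ for every $x\in X_1$. This contradicts Theorem \ref{thm-gen}. \qed

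\end{document}
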